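# Improved Approximation Algorithms for All Hereditary Subgraph Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hereditary subgraph problem asks for a largest induced subgraph that has a fixed hereditary property, such as being perfect or being a comparability graph. For a general property, the best known approximation ratio on $n$-vertex graphs has been $O(n/\log n)$, due to Halldórsson (J. Graph Algorithms Appl., 2000).

We show that every such problem can be approximated to within a factor of $n/2^{\Omega(\sqrt{\log n})}$ in randomized polynomial time. The property may have infinitely many minimal forbidden subgraphs, and it need not even be decidable. The result holds with vertex weights, for the associated partition problem, and for digraphs, tournaments, and edge-colored graphs. Replacing $\sqrt{\log n}$ by a function of larger order for any one nontrivial property would give the same improvement for the maximum independent set problem.

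The main ingredient is an algorithmic Erdős–Hajnal theorem for hidden subgraphs. For graphs, it says that if an unknown $2^{-c\sqrt{\log n}}$ fraction of the vertices spans no induced copy of a fixed graph, then a clique or an independent set of size $2^{c\sqrt{\log n}}$ can be found efficiently.

## 1 Introduction

A graph property is *hereditary* if it is preserved under taking induced subgraphs. It is *nontrivial* if it holds for arbitrarily large graphs but not for all graphs. Every hereditary property $\Pi$ defines an optimization problem: given a graph, find a largest induced subgraph that satisfies $\Pi$. Lewis and Yannakakis [15] proved that this problem is NP-hard for every nontrivial $\Pi$, and Lund and Yannakakis [17] proved that it is hard to approximate. Feige and Kogan [7] later ruled out a ratio of $n^{1-\varepsilon}$, for every nontrivial $\Pi$ and every $\varepsilon>0$, unless $\mathsf{NP}=\mathsf{ZPP}$.

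We treat graphs and their directed and colored variants together. Fix a finite set $T$ of *types* with an involution $\tau\mapsto\bar\tau$. A *$T$-graph* $G$ assigns a type $G(u,v)\in T$ to every ordered pair of distinct vertices, such that $G(v,u)=\overline{G(u,v)}$. Graphs and tournaments have two types, digraphs have four, and edge-colored complete graphs have one for each color.

A hereditary property $\Pi$ is a class of $T$-graphs closed under isomorphism and under taking induced subgraphs. We always assume that it contains the one-vertex $T$-graph. A vertex set $S$ is a *$\Pi$-set* if $G[S]\in\Pi$. Let $\alpha_\Pi(G)$ denote the largest size of a $\Pi$-set, and let $\chi_\Pi(G)$ denote the smallest number of $\Pi$-sets that partition the vertices. Logarithms are to base $2$.

On the algorithmic side, Halldórsson [10] obtained a ratio of $O(n/\log n)$ for general hereditary properties, by exhaustive search in blocks of logarithmic size. He obtained a better ratio, still of the form $n/\mathrm{polylog}(n)$, for properties that fail for some clique or some independent set. For the independent set problem itself, Feige [6] achieved $O(n(\log\log n)^2/\log^3 n)$. Recently, Lovett [16] achieved $n/2^{\Omega((\log n)^{1/3})}$ in quasi-polynomial time.

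The last two algorithms rely on the presence of an independent set of size $n^{1-o(1)}$, and a general property does not provide one. A perfect subgraph of linear size, for example, may have no clique or independent set larger than $\sqrt n$. To our knowledge, Halldórsson's general bound has not been improved, and it was open whether every hereditary property admits a saving of more than a polylogarithmic factor over the trivial ratio $n$.

### 1.1 Our Contribution

We answer this question affirmatively. We first state a general result on finding $\Pi$-sets of a very simple form, and then derive the approximation algorithms from it.

#### 1.1.1 Safe palettes in hidden subgraphs

Membership in $\Pi$ may depend on forbidden subgraphs of every size, so an algorithm needs some reason to know that its output is feasible. The following notion supplies one.

**Definition 1.1 (Safe Palettes).** A *palette* is a set $P\subseteq T$. A $T$-graph $G$ is *$P$-ordered* if its vertices can be linearly ordered so that $G(u,v)\in P$ whenever $u<v$. A palette $P$ is *safe* for $\Pi$ if every $P$-ordered $T$-graph belongs to $\Pi$.

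For perfect graphs, the nonempty safe palettes are $\{\text{edge}\}$ and $\{\text{non-edge}\}$. For acyclic digraphs, the palette $\{\text{no arc},\text{forward arc}\}$ is safe. The empty palette is always safe.

**Theorem 1.2.** *For every hereditary property $\Pi$ there exist a constant $c>0$ and a randomized polynomial-time algorithm with the following guarantee. Given a $T$-graph $G$ on $n$ vertices, the algorithm returns a nonempty set $S$ such that $G[S]$ is $P$-ordered for some safe palette $P$. If $n$ is sufficiently large and $\alpha_\Pi(G)\ge n/2^{c\sqrt{\log n}}$, then $|S|\ge 2^{c\sqrt{\log n}}$ with probability at least $1-2^{-n}$.*

Only a finite amount of information about $\Pi$ is built into the algorithm, and no membership oracle is used. Taking $\Pi$ to be the class of graphs with no induced copy of $H$ gives the following.

**Corollary 1.3.** *For every graph $H$ on at least two vertices there exist $c>0$ and a randomized polynomial-time algorithm with the following guarantee. Given a graph on $n$ vertices, some $n/2^{c\sqrt{\log n}}$ of which span no induced copy of $H$, it finds with high probability a clique or an independent set of size $2^{c\sqrt{\log n}}$.*

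When the hidden subgraph is the whole graph, this is the bound of Erdős and Hajnal [4].

Let us describe the proof of Theorem 1.2. The argument of [4] repeatedly finds two large sets between which almost all pairs have the same type, and recurses into both. We must do this without knowing the optimal solution $I$, while keeping $I$ dense in both sets. We prove that one can always make one of two moves:

- find two large sets, joined almost entirely by types from a safe palette, in each of which $I$ retains half of its density;
- find a subset in which the density of $I$ is noticeably larger.

A single potential function charges both moves. Interleaving them, rather than completing one process before starting the other, preserves the exponent $\sqrt{\log n}$.

#### 1.1.2 Approximation algorithms for hereditary properties

Theorem 1.2 has the following two consequences.

**Theorem 1.4.** *For every hereditary property $\Pi$, a maximum-weight $\Pi$-set in a $T$-graph on $n$ vertices with nonnegative vertex weights can be approximated to within a factor of $n/2^{\Omega(\sqrt{\log n})}$ in randomized polynomial time.*

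**Theorem 1.5.** *For every hereditary property $\Pi$, there is a randomized polynomial-time algorithm that partitions a $T$-graph $G$ on $n$ vertices into $\Pi$-sets, whose number is with high probability at most $\big(n/2^{\Omega(\sqrt{\log n})}\big)\cdot\chi_\Pi(G)$.*

Theorem 1.4 covers, for instance, perfect, comparability, permutation, and circle graphs. Theorem 1.5 covers the cochromatic number and partitions into perfect subgraphs. The constants in the exponents depend on $\Pi$, and we make no attempt to optimize them.

Up to these constants, no nontrivial property is easier than that of being an independent set. The next statement is a quantitative form of the theorem of Feige and Kogan [7], included for completeness.

**Theorem 1.6.** *Let $\Pi$ be a nontrivial hereditary property, and let $g(n)\ge\log^4 n$. Suppose that a largest $\Pi$-set can be approximated to within a factor of $n/g(n)$ in randomized polynomial time. Then a largest independent set in a graph can be approximated to within a factor of $O(n/g(n)^{\delta})$ in randomized polynomial time, where $\delta=\delta(\Pi)>0$.*

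Khot and Ponnuswami [14] proved that for every $\varepsilon>0$, the independent set problem cannot be approximated to within $n/2^{(\log n)^{3/4+\varepsilon}}$ unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(2^{\mathrm{polylog}(n)})$. Under this assumption, the best attainable exponent of $\log n$ therefore lies between $1/2$ and $3/4$ for every nontrivial hereditary property. We do not close this remaining gap.

### 1.2 Related Work

The closest earlier work is that of Lovett [16], who uses density increments to find a sparse set in a graph that has a large independent set. His key step is that a positive semidefinite matrix has nonnegative odd entrywise moments. That step builds on work of Kelley and Meka [13] and of Kelley, Lovett, and Meka [12], and a related argument appears in [11]. Our Lemma 3.2 is a dual form of it. The dual form lets us compute the increments directly, without conditioning a solution of a semidefinite hierarchy, and this keeps the running time polynomial.

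Lemma 2.1 and the recursion on pairs of sets go back to Erdős and Hajnal [4] (see also Fox and Sudakov [8]). The best published general bound for their problem is $2^{\Omega(\sqrt{\log n\log\log n})}$ [2], so raising the exponent $1/2$ in Corollary 1.3 would also improve that bound. Approximation by repeatedly removing subgraphs is due to Boppana and Halldórsson [1]. The related problem of testing for a linear-size induced substructure with a hereditary property is studied in [3].

### 1.3 Outline

Section 2 shows how to find two sets joined by a safe palette inside a set that has few forbidden subgraphs. Section 3 shows how to find a density increment when forbidden subgraphs are plentiful. Section 4 combines the two to prove Theorem 1.2, and Section 5 proves Theorems 1.4, 1.5, and 1.6.

## 2 Finding Safe Pairs

Fix a hereditary property $\Pi$. For every unsafe palette $P$, fix a $P$-ordered $T$-graph $H_P\notin\Pi$. An unsafe palette is nonempty, so $H_P$ can be enlarged while remaining $P$-ordered and outside $\Pi$. We may thus assume that all the $H_P$ have the same number $h\ge2$ of vertices.

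Call a set of $h$ vertices *bad* if it is not a $\Pi$-set. A $\Pi$-set contains no bad set. Our algorithms know the safe palettes, the $T$-graphs $H_P$, and the $h$-vertex members of $\Pi$.

We begin with a standard counting lemma, in a constructive form.

**Lemma 2.1.** *Let $0<y\le 1/(2h)$, let $V_1,\dots,V_h$ be disjoint nonempty vertex sets, and let $\tau_{ij}\in T$ for $i<j$. Suppose that fewer than $y^{h^2}\prod_i|V_i|$ tuples $(v_1,\dots,v_h)\in\prod_iV_i$ satisfy $G(v_i,v_j)=\tau_{ij}$ for all $i<j$. Then one can find in polynomial time indices $i<j$ and sets $V_i'\subseteq V_i$, $V_j'\subseteq V_j$, of sizes at least $y^h|V_i|$ and $y^h|V_j|$, such that at most a $y$ fraction of the pairs in $V_i'\times V_j'$ have type $\tau_{ij}$.*

**Proof.** We explore a search tree. A node at depth $i-1$ is a tuple $(v_1,\dots,v_{i-1})$ with the prescribed types. For $j\ge i$, let $W_j\subseteq V_j$ consist of the vertices that have the prescribed types with all of $v_1,\dots,v_{i-1}$. We maintain that $|W_j|\ge y^{i-1}|V_j|$.

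For $j>i$, let $D_j$ be the set of $v\in W_i$ such that $G(v,w)=\tau_{ij}$ for fewer than $y|W_j|$ vertices $w\in W_j$. If $|D_j|\ge y|W_i|$ for some $j$, then $D_j$ and $W_j$ are the required sets. Otherwise, at least $(1-hy)|W_i|\ge y^i|V_i|$ vertices of $W_i$ lie in no $D_j$. Each of them, taken as $v_i$, gives a child that satisfies the invariant.

If the search never finds the required sets, then the tree has at least $\prod_i y^i|V_i|\ge y^{h^2}\prod_i|V_i|$ nodes at depth $h$, contrary to the assumption. The tree has polynomial size because $h$ is a constant. ∎

A pair $(A,B)$ of disjoint vertex sets is *$x$-safe*, with palette $P$, if $P$ is safe and every $u\in A$ has at most $x|B|$ vertices $v\in B$ with $G(u,v)\notin P$. We obtain such a pair by using Lemma 2.1 to eliminate one type at a time.

**Lemma 2.2.** *There is an integer $C=C(\Pi)$ such that the following holds for all sufficiently small rational $x>0$ and all $N\ge x^{-C}$. Given a set $W$ of at least $xN$ vertices that contains at most $x^CN^h$ bad sets, one can find in polynomial time an $x$-safe pair $(A,B)$ in $W$, together with its palette, such that $|A|=|B|=\lceil x^CN\rceil$.*

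**Proof.** By Ramsey's theorem, there is a constant $k$ such that every coloring of the pairs of $[k]$ by palettes has a monochromatic set of size $h$. Put
$$\ell=|T|\tbinom k2,\qquad \lambda=4h+2,\qquad E=\lambda^\ell,\qquad C=5h^2E,$$
and let $y_r=x^{\lambda^{\ell+1-r}}$ for $r\in[\ell]$.

Choose disjoint blocks $V_1,\dots,V_k\subseteq W$, each of size $\lfloor |W|/k\rfloor\ge x^2N$, and set $P_{ij}=T$ for all $i<j$. As long as no $P_{ij}$ is safe, perform the following round, where $r$ denotes the number of the round.

1. Choose $h$ blocks, all of whose pairs have the same palette $P$. This palette is unsafe.
2. Apply Lemma 2.1 to these blocks, in increasing order of index, with $y=y_r$. The prescribed types are those of $H_P$, listed in an order that shows it is $P$-ordered.
3. The lemma returns subsets of two blocks $V_i,V_j$, $i<j$, between which some type $\tau\in P$ has density at most $y_r$. Replace the two blocks by these subsets, and remove $\tau$ from $P_{ij}$.

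Every round removes a type from a palette, and the empty palette is safe, so there are at most $\ell$ rounds. Throughout the process, every block has size at least
$$x^2N\prod_{r=1}^{\ell}y_r^h\ \ge\ x^{2hE+2}N\ \ge\ x^{3hE}N.$$
Lemma 2.1 is applicable in every round. Indeed, distinct tuples with the types of $H_P$ form distinct bad sets, and
$$y_r^{h^2}(x^{3hE}N)^h\ge x^{4h^2E}N^h>x^CN^h.$$

At the end, some palette $P=P_{ij}$ is safe. Consider a type that was removed from it in round $r$. A later round $r'$ multiplies the density of this type between $V_i$ and $V_j$ by at most $y_{r'}^{-2h}$. Its final density is therefore at most
$$y_r\prod_{r'>r}y_{r'}^{-2h}\ \le\ x^{\lambda^{\ell+1-r}-4h\lambda^{\ell-r}}\ \le\ x^2 .$$
Hence at most a $|T|x^2\le x/2$ fraction of the pairs in $V_i\times V_j$ have a type outside $P$.

Let $s=\lceil x^CN\rceil$, and note that both blocks have size at least $2s$. Let $B$ consist of the $s$ vertices of $V_j$ that lie in the fewest such pairs. The fraction of such pairs in $V_i\times B$ is still at most $x/2$. By Markov's inequality, at least half of the vertices of $V_i$ lie in at most $x|B|$ of them. Let $A$ consist of $s$ of these vertices. ∎

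## 3 Finding Density Increments

We now fix the parameters used in this section and the next. With $h$ and $C$ as above, define the constants
$$\gamma_1=\tfrac12,\qquad \gamma_r=\gamma_{r-1}^2/10^4\quad(2\le r\le h),\qquad \gamma=\gamma_h/2,\qquad \varepsilon=\gamma/20,\qquad \eta=\varepsilon/10 .$$
Each is the reciprocal of an integer. Let $c_0>0$ be a rational number with $c_0^2(C+4h+2)/\eta\le 2/5$. For an input on $n$ vertices, put
$$a=\lfloor c_0\sqrt{\log n}\rfloor,\qquad x=2^{-a}.$$
Let $q$ be the smallest odd integer that is at least $(C+4h+1)a$, and put
$$p=\frac q{q-1},\qquad Q=\frac q\eta .$$
The choice of $c_0$ ensures that
$$Qa\le\tfrac25\log n. \tag{1}$$
We assume throughout that $n$ is sufficiently large, so that $x$ is smaller than any given positive constant. Our algorithms sample from explicitly given rational distributions, which can be done in polynomial time with exponentially small error.

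Let $U$ be a set of $N\le n$ vertices, and let $\mu$ be the uniform distribution on $U$. Let $I\subseteq U$ be a set that is unknown to the algorithm. For a nonempty $X\subseteq U$, write $d(X)=|I\cap X|/|X|$. Put $\rho=d(U)$, assume that $\rho\ge x$, and let $F=1_I/\rho$.

- A nonempty set $X\subseteq U$ is an *increment* if $d(X)\ge(1+\eta)\,\rho\,\mu(X)^{-1/Q}$.
- A function $w:U\to\mathbb R_{\ge0}$ is a *witness* if $\mathbb E_\mu[wF]>\mathbb E_\mu[w]+\varepsilon\|w\|_{L^p(\mu)}$.

Thus an increment may be small, provided that the gain in density is correspondingly large.

### 3.1 From witnesses to increments

**Lemma 3.1.** *Given $w:U\to\mathbb Q_{\ge0}$, one can compute in polynomial time a list of at most $2^q$ subsets of $U$ such that, if $w$ is a witness, then one of them is an increment.*

**Proof.** We may assume that $w^*=\max w$ is positive. Let $k=\lceil\log_{1+\eta}(N/\eta)\rceil=O(\log n)$, so that $k\le2^q$. List the sets
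$$X_i=\{v:(1+\eta)^{-i}<w(v)/w^*\le(1+\eta)^{1-i}\},\qquad i\in[k].$$
Suppose that none of them is an increment. All norms in this proof are taken with respect to $\mu$.

Let $p'=Q/(Q-1)$. For every $i$ we have $\mathbb E[1_{X_i}F]\le(1+\eta)\mu(X_i)^{1/p'}$, and hence $\mathbb E[w1_{X_i}F]\le(1+\eta)^2\|w1_{X_i}\|_{p'}$. By Hölder's inequality,
$$\sum_i\|w1_{X_i}\|_{p'}\le k^{1/Q}\|w\|_{p'}\le2^\eta\|w\|_{p'}\le(1+\eta)\|w\|_{p'}.$$
Since $1/p'=(1-\eta)+\eta/p$, we also have
$$\|w\|_{p'}\le\|w\|_1^{1-\eta}\|w\|_p^\eta\le\|w\|_1+\eta\|w\|_p.$$
Outside the listed sets, $w\le\eta w^*/N\le\eta\|w\|_1$. Using $\mathbb E F=1$ and $\|w\|_1\le\|w\|_p$, we obtain
$$\mathbb E[wF]\le\eta\|w\|_1+(1+\eta)^3\big(\|w\|_1+\eta\|w\|_p\big)\le\|w\|_1+10\eta\|w\|_p .$$
As $10\eta=\varepsilon$, the function $w$ is not a witness. ∎

### 3.2 Positive semidefinite completion

The next lemma makes a nonnegative matrix positive semidefinite by adding a nonnegative matrix of comparable norm.

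**Lemma 3.2.** *Let $\nu$ be a rational probability distribution with finite support $S$. Let $M$ be a symmetric nonnegative rational $S\times S$ matrix with $\|M\|_{L^p(\nu\times\nu)}\le2$. One can compute in polynomial time a symmetric nonnegative matrix $B$ such that $\|B\|_{L^p(\nu\times\nu)}\le3$ and $M+B\succeq0$.*

**Proof.** Norms and inner products of matrices are taken with respect to $\nu\times\nu$. Let $Y\succeq0$ have trace $1$, and let $Y_+$ and $Y_-$ be its entrywise positive and negative parts. By the Schur product theorem, the entrywise $q$th power of $Y$ is positive semidefinite, so $\mathbb E[Y(u,v)^q]\ge0$. Since $q$ is odd, this means that $\|Y_-\|_q\le\|Y_+\|_q$. Hölder's inequality now gives
$$\langle M,Y\rangle\ge-\langle M,Y_-\rangle\ge-2\|Y_+\|_q .$$

The matrix $B_Y$ with entries $2Y_+(u,v)^{q-1}/\|Y_+\|_q^{q-1}$ is symmetric and nonnegative. It satisfies $\|B_Y\|_p=2$ and $\langle B_Y,Y\rangle=2\|Y_+\|_q$. Hence $\langle M+B_Y,Y\rangle\ge0$.

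Apply the minimax theorem to two compact convex sets: the symmetric nonnegative matrices of $p$-norm at most $2$, and the positive semidefinite matrices of trace $1$. It yields a single matrix $B_0$ in the first set such that $\langle M+B_0,Y\rangle\ge0$ for all $Y\succeq0$. As $\nu$ is positive on $S$, it follows that $M+B_0\succeq0$.

It remains to compute a solution. The matrices that satisfy the conclusion form a convex set, and their entries are at most $3/\min_{u\in S}\nu(u)^2$. Let $J$ be the all-ones matrix. Every symmetric matrix within entrywise distance $1/(8|S|)$ of $B_0+(\mathrm{Id}+J)/4$ belongs to this set and has $p$-norm at most $21/8$. Nonnegativity and positive semidefiniteness have exact separation oracles. For the norm constraint, approximate evaluation suffices, because $21/8<3$. The ellipsoid method [9] therefore finds a rational solution in polynomial time. ∎

### 3.3 Finding witnesses

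A distribution on $U^r$ is *exchangeable* if it is invariant under permuting the coordinates. Suppose that such a distribution has small atoms, and that each coordinate hits $I$ about as often as a uniform vertex does. We show that if it never produces a tuple inside $I$, then it leads to a witness.

**Lemma 3.3.** *For every $r\in[h]$ there is a randomized polynomial-time algorithm with the following guarantee. Its input is an exchangeable rational distribution $\pi$ on $U^r$ whose atoms are at most $2^qx^{4r}/N^r$, and its output is a function $w:U\to\mathbb Q_{\ge0}$. Let $\nu$ be the marginal of $\pi$ on one coordinate. If*
$$\pi(I^r)=0\qquad\text{and}\qquad\nu(I)\ge(1-\gamma_r)\rho,$$
*then $w$ is a witness with probability at least $x^{4r}$.*

**Proof.** We use induction on $r$. For $r=1$ the two conditions contradict each other, so there is nothing to prove. Let $r\ge2$, and put $\delta=\gamma_{r-1}$ and $K=100/\delta$. Then $\gamma_r=1/K^2$ and $\varepsilon,x\le1/K^2$.

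Unless stated otherwise, functions and matrices are defined on the support of $\nu$, and expectations, inner products, and norms are taken with respect to $\nu$. For a matrix $Z$, we write $(Zf)(u)=\mathbb E_{v}[Z(u,v)f(v)]$.

*The matrices.* Let $\phi(u)=N\nu(u)$, so that $\phi\le2^q$. Let $\pi_2$ be the marginal of $\pi$ on two coordinates, and define
$$M(u,v)=\frac{\pi_2(u,v)}{\nu(u)\nu(v)}\le\frac{2^q}{\phi(u)\phi(v)} .$$
This matrix is symmetric, and each of its rows has mean $1$. By the Cauchy–Schwarz and Jensen inequalities, and since $\mathbb E[1/\phi]\le1$,
$$\|M\|_p^p=\mathbb E_{\pi_2}\big[M^{1/(q-1)}\big]\le2^p\,\mathbb E\big[\phi^{-2/(q-1)}\big]\le2^p .$$
Let $B$ be the matrix given by Lemma 3.2.

Compute a set $L$ that contains every $u$ with $\|B(u,\cdot)\|_p\le K/2$ and no $u$ with $\|B(u,\cdot)\|_p>K$. Since $\mathbb E_u\|B(u,\cdot)\|_p\le3$, we have $\nu(L)\ge1-6/K$. Let $M_L$ and $B_L$ be obtained from $M$ and $B$ by setting the rows and columns outside $L$ to zero. Then $M_L+B_L\succeq0$. The row means $m=M_L1$ and $b=B_L1$ satisfy
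$$0\le m\le1,\qquad 0\le b\le K,\qquad \mathbb E[m]=\pi_2(L\times L)\ge1-12/K .$$
Put $g_*=K+2-2m-b$, so that $0\le g_*\le K+2$.

*The algorithm.* Choose one of the following four options uniformly at random. Functions are extended by zero outside the support of $\nu$.

1. Return $\phi$.
2. Return $\phi g_*$.
3. Draw $u\sim\nu$, and return $\phi\cdot B_L(u,\cdot)$.
4. Draw $u\sim\nu$. If $\phi(u)<x^3$, return the zero function. Otherwise, run the algorithm for $r-1$ on the distribution $\pi_u$ of the remaining coordinates, conditioned on the first being $u$.

The call in option 4 is legitimate, because $\pi_u$ is exchangeable and its atoms are at most $2^qx^{4r-3}/N^{r-1}$.

*The analysis.* We may assume that options 1 and 2 do not return witnesses, and that option 3 returns one with probability less than $x^3$. Otherwise the algorithm succeeds with probability at least $x^3/4\ge x^{4r}$. We show that option 4 then succeeds often enough.

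For every $g\ge0$, the bound $\phi\le2^q$ gives $\|\phi g\|_{L^p(\mu)}\le2\|g\|_p$. Hence, if $\phi g$ is not a witness, then
$$\langle F,g\rangle\le\mathbb E[g]+2\varepsilon\|g\|_p. \tag{2}$$
Applying (2) with $g=1$, and using the assumption on $\nu(I)$, we get
$$1-1/K^2\le\mathbb E[F]\le1+2\varepsilon. \tag{3}$$
Applying (2) with $g=g_*$, we get
$$\begin{aligned}\langle F,2m+b\rangle&=(K+2)\,\mathbb E[F]-\langle F,g_*\rangle\\&\ge\mathbb E[2m+b]-(K+2)(1/K^2+2\varepsilon)\ \ge\ \mathbb E[2m+b]-4/K.\end{aligned}\tag{4}$$
Next, apply (2) to the rows of $B_L$. It gives $(B_LF)(u)\le b(u)+2\varepsilon K$ for all $u$ outside a set of measure less than $x^3$. On that set, $F(u)\cdot(B_LF)(u)\le K/x^2$, because $F\le1/x$. Therefore
$$\langle F,B_LF\rangle\le\langle F,b\rangle+2\varepsilon K(1+2\varepsilon)+Kx\le\langle F,b\rangle+4/K. \tag{5}$$

We now use positive semidefiniteness, followed by (5) and (4):
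$$\begin{aligned}0&\le\langle F-1,(M_L+B_L)(F-1)\rangle\\&=\langle F,M_LF\rangle+\langle F,B_LF\rangle-2\langle F,m+b\rangle+\mathbb E[m+b]\\&\le\langle F,MF\rangle-\langle F,2m+b\rangle+\mathbb E[m+b]+4/K\\&\le\langle F,MF\rangle-\mathbb E[m]+8/K .\end{aligned}$$
It follows that $\langle F,MF\rangle\ge1-20/K=1-\delta/5$.

Let $\nu_u$ be the marginal of $\pi_u$. Let $I'$ be the set of $u\in I$ in the support of $\nu$ for which $\nu_u(I)\ge(1-\delta)\rho$. By (3),
$$\langle F,MF\rangle=\frac1{\rho^2}\sum_{u\in I}\nu(u)\,\nu_u(I)\le\frac{\nu(I')}{\rho^2}+(1-\delta)(1+2\varepsilon).$$
Since $2\varepsilon\le\delta/5$, comparing the last two bounds gives $\nu(I')\ge\delta\rho^2/2\ge2x^3$.

The vertices with $\phi(u)<x^3$ have total measure at most $x^3$. So with probability at least $x^3$, option 4 draws a vertex $u\in I'$ with $\phi(u)\ge x^3$. For such a vertex, $\pi_u(I^{r-1})=0$ and $\nu_u(I)\ge(1-\gamma_{r-1})\rho$. By induction, the algorithm succeeds with probability at least $\frac14x^3\cdot x^{4(r-1)}\ge x^{4r}$. ∎

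## 4 The Algorithm

We keep the parameters and notation of Section 3. We first design a procedure that makes one of the two moves described in the introduction, and then use it recursively.

### 4.1 A single step

**Lemma 4.1.** *There is a randomized polynomial-time algorithm $\mathsf{Step}$ that, given a set $U$ of $N\ge\sqrt n$ vertices, returns either a subset of $U$ or an $x$-safe pair in $U$ with its palette. For every $\Pi$-set $I\subseteq U$ of density $\rho\ge x$, with probability at least $2^{-2q}$ the output is either*

- *an increment, or*
- *an $x$-safe pair $(A,B)$ with $|A|=|B|\ge2^{-q}N$ and $d(A),d(B)\ge\rho/2$.*

**Proof.** Note that $N\ge x^{-C}$, and put $D=\lfloor x^CN^{h-1}\rfloor\ge x^CN^{h-1}/2$. Greedily construct an inclusion-maximal family $\mathcal F$ of bad subsets of $U$ in which every vertex lies in at most $D$ members. Let $W$ be the set of vertices that lie in fewer than $D$ members. By maximality, every bad subset of $W$ belongs to $\mathcal F$. Hence $W$ contains at most $DN\le x^CN^h$ bad sets.

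In each of the two cases below, the algorithm selects either a safe pair or a function. A selected pair is returned. A selected function is passed to Lemma 3.1, and a uniformly random member of the resulting list is returned. It thus suffices to select, with probability at least $2^{-q}$, a witness or a pair as in the statement.

*Case 1: $|W|\le\gamma N$.* In this case $DN/2\le h|\mathcal F|\le DN$. Let $\pi$ be the distribution of a uniformly random member of $\mathcal F$, listed in a uniformly random order. It is exchangeable, and its atoms are at most
$$\frac2{DN}\le\frac{4x^{-C}}{N^h}\le\frac{2^qx^{4h}}{N^h}.$$
With probability $1/2$, select the function $1_W$. Otherwise, select the output of Lemma 3.3 on $\pi$, with $r=h$.

If $1_W$ is a witness, we are done. If it is not, then
$$|I\cap W|/|I|=\mathbb E_\mu[1_WF]\le\gamma+\varepsilon\le\gamma_h.$$
The marginal $\nu$ of $\pi$ gives every vertex outside $W$ probability $D/(h|\mathcal F|)\ge1/N$, so $\nu(I)\ge(1-\gamma_h)\rho$. Moreover, $\pi(I^h)=0$, because $I$ contains no bad set. By Lemma 3.3, a witness is selected with probability at least $x^{4h}/2\ge2^{-q}$.

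*Case 2: $|W|>\gamma N$.* As long as at least $\gamma N/2\ge xN$ vertices of $W$ remain, use Lemma 2.2 to find an $x$-safe pair among them, and remove its vertices. This produces disjoint pairs $(A_1,B_1),\dots,(A_k,B_k)$. All their sides have the same size, which is at least $x^CN\ge2^{-q}N$, and their union $Z$ satisfies $\mu(Z)\ge\gamma/2$.

Select uniformly among the $k$ pairs, the indicator functions of the $2k$ sides, and the function $1_{U\setminus Z}$. The number of options is $3k+1\le2x^{-C}\le2^q$, so it is enough to show that one of them is good.

Suppose that none of the functions is a witness. Every side $X$ then satisfies
$$\mathbb E_\mu[1_XF]\le\mu(X)+\varepsilon\mu(X)^{1-1/q}\le(1+2\varepsilon)\mu(X),$$
and so $d(X)\le1.1\rho$. Since $1_{U\setminus Z}$ is not a witness and $\mathbb E_\mu F=1$, we also have
$$\mathbb E_\mu[1_ZF]\ge\mu(Z)-\varepsilon\ge0.9\,\mu(Z),$$
that is, $d(Z)\ge0.9\rho$. Hence some pair satisfies $d(A_i)+d(B_i)\ge1.8\rho$, and both of its sides have density at least $0.7\rho$. ∎

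### 4.2 The recursion

A *safe tree* of height $0$ is a single vertex. A safe tree of height $j\ge1$ is a union of two disjoint safe trees $S_1,S_2$ of height $j-1$, together with a safe palette $P$ such that $G(u,v)\in P$ for all $u\in S_1$ and $v\in S_2$. Different nodes of the tree may use different palettes. The following lemma passes to a single one.

**Lemma 4.2.** *Given a safe tree of height $j$, one can find in polynomial time a safe palette $P$ and a $P$-ordered subset of the tree of size at least $2^{j/2^{|T|}}$.*

**Proof.** We construct, for every safe palette $P$, a nonempty $P$-ordered subset $S^P$, such that $\prod_P|S^P|\ge2^j$. The lemma follows because there are at most $2^{|T|}$ palettes.

For $j=0$, every $S^P$ is the single vertex. For $j\ge1$, apply the construction to $S_1$ and $S_2$. If $P$ is the palette at the root, let $S^P=S_1^P\cup S_2^P$, with $S_1^P$ placed first in the order. For every other safe $P$, let $S^P$ be the larger of $S_1^P$ and $S_2^P$. Then
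$$\prod_P|S^P|\ge\prod_P|S_1^P|+\prod_P|S_2^P|\ge2^j. \qquad ∎$$

We can now prove the main theorem.

**Proof of Theorem 1.2.** We define a recursive algorithm $\mathsf{Search}(U,j,t)$, which either fails or returns a safe tree of height $j$ inside $U$.

1. If $|U|<\sqrt n$, fail. Otherwise, if $j=0$, return any vertex of $U$. Otherwise, if $t=0$, fail.
2. Perform $2^{2q+2}$ independent trials, and return the first tree that is found. Each trial runs $\mathsf{Step}$ on $U$ and continues as follows.
   - If the output is a set $X$, run $\mathsf{Search}(X,j,t-1)$.
   - If the output is a pair $(A,B)$ with palette $P$, run $\mathsf{Search}(A,j-1,t-1)$. If this returns a tree $S_1$, let
   $$B'=\{v\in B: G(u,v)\in P\text{ for all }u\in S_1\}$$
   and run $\mathsf{Search}(B',j-1,t-1)$. If this returns a tree $S_2$, the trial has found the tree $S_1\cup S_2$.
3. If no trial finds a tree, fail.

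Whatever the random choices, a returned set is a safe tree of height $j$.

Fix a largest $\Pi$-set $I$ of $G$, and write $d(U)=|I\cap U|/|U|$. Call a triple $(U,j,t)$ *promising* if $\rho=d(U)$ satisfies
$$\text{(i)}\ \ \rho\ge4^jx,\qquad\text{(ii)}\ \ \rho^Q|U|\ge2^{3Qj}\sqrt n,\qquad\text{(iii)}\ \ (1+\eta)^t\rho\ge8^j .$$
We prove by induction on $t$ that $\mathsf{Search}$ succeeds on every promising triple with probability at least $1/2$.

By (ii), $|U|\ge\sqrt n$, so the claim holds when $j=0$. If $j\ge1$, then (iii) forces $t\ge1$. Consider one trial, and apply Lemma 4.1 to the $\Pi$-set $I\cap U$. With probability at least $2^{-2q}$, one of the following two events occurs.

*The output is an increment $X$.* Then $d(X)\ge(1+\eta)\rho$ and $d(X)^Q|X|\ge\rho^Q|U|$. Hence $(X,j,t-1)$ is promising, and the trial succeeds with probability at least $1/2$.

*The output is a pair $(A,B)$ as in Lemma 4.1.* For any tree $S_1\subseteq A$ returned by the first call, the safety of the pair and (i) give
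$$|B\setminus B'|\le2^{j-1}x|B|\le\rho|B|/4 .$$
Thus each $Y\in\{A,B'\}$ satisfies $d(Y)\ge\rho/4$ and $|Y|\ge2^{-q-1}|U|$. The triple $(Y,j-1,t-1)$ then satisfies (i). It satisfies (ii) because $4^{-Q}2^{-q-1}\ge2^{-3Q}$, and (iii) because $4(1+\eta)\le8$. Both calls are therefore made on promising triples, and the trial succeeds with probability at least $1/4$.

Altogether, a trial succeeds with probability at least $2^{-2q-2}$. All the trials fail with probability at most $1/e$, which completes the induction.

Now put $c=c_0/2^{|T|+3}$, $j=\lfloor a/4\rfloor$, and $t=2a/\eta$, and let $V$ be the vertex set of $G$. If $\alpha_\Pi(G)\ge n/2^{c\sqrt{\log n}}$, then $d(V)\ge2^{-a/2}$, and the triple $(V,j,t)$ is promising:

- (i) holds because $4^jx\le2^{-a/2}$.
- (ii) holds because $Qa/2+3Qj\le5Qa/4\le\frac12\log n$, by (1).
- (iii) holds because $(1+\eta)^t\ge2^{2a}$ and $8^j\le2^{3a/4}$.

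The final algorithm runs $\mathsf{Search}(V,j,t)$ independently $n$ times. If some run returns a tree, it applies Lemma 4.2 and obtains a set of size at least $2^{j/2^{|T|}}\ge2^{c\sqrt{\log n}}$. Otherwise, it returns a single vertex. Under the assumption on $\alpha_\Pi(G)$, all runs fail with probability at most $2^{-n}$.

Finally, each call makes at most $2^{2q+3}$ recursive calls, and the depth of the recursion is at most $t$. The total number of calls is $2^{O(qt)}=2^{O(a^2)}=n^{O(1)}$, so the running time is polynomial. ∎

## 5 Approximation and Hardness

### 5.1 Weights and partitions

Let $c$ be the constant of Theorem 1.2, let $n$ be sufficiently large, and put $g=2^{c\sqrt{(\log n)/2}}$. Theorem 1.2 has the following consequence for every set $U$ of at least $\sqrt n$ vertices. If $\alpha_\Pi(G[U])\ge|U|/g$, then we find a $\Pi$-set of size at least $g$ in $U$, except with probability $2^{-\sqrt n}$.

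**Proof of Theorem 1.4.** Let $\omega$ be the largest weight of a vertex. The vertices of weight at most $\omega/n$ have total weight at most $\omega$. Partition the other vertices into at most $\lceil\log n\rceil$ classes, such that the weights within a class differ by a factor of at most $2$. Run the algorithm of Theorem 1.2 on each nonempty class.

On a class $U$, the output has size at least $(g/n)\cdot\alpha_\Pi(G[U])$ with high probability. Indeed, if $\alpha_\Pi(G[U])\le n/g$, a single vertex suffices. Otherwise $|U|\ge\sqrt n$ and $\alpha_\Pi(G[U])\ge|U|/g$, so the output has size at least $g$.

By heredity, an optimal solution meets every class in a $\Pi$-set. Its weight is therefore at most $\omega$ plus $2n/g$ times the total weight of the outputs. Returning the heaviest among the outputs and a vertex of weight $\omega$ gives a ratio of $O(n\log n/g)=n/2^{\Omega(\sqrt{\log n})}$. ∎

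**Proof of Theorem 1.5.** While at least $\sqrt n$ vertices remain, apply Theorem 1.2 to them, and remove the returned set as a new part. Then place every remaining vertex in a part of its own.

If $\chi_\Pi(G)>g$, the number of parts is at most $n\le(n/g)\cdot\chi_\Pi(G)$. If $\chi_\Pi(G)\le g$, then every vertex set $U$ contains a $\Pi$-set of size at least $|U|/g$. With high probability every removed set then has size at least $g$, and the number of parts is at most $n/g+\sqrt n$. ∎

### 5.2 A reduction from independent set

**Proof of Theorem 1.6.** Since $\Pi$ has arbitrarily large members, Ramsey's theorem shows that some palette $\{\tau\}$ is safe. Fix a $T$-graph $H\notin\Pi$, let $k\ge2$ be its number of vertices, and put $\theta=|T|^{-\binom k2}$.

Given a graph $G$ on $[n]$, define a random $T$-graph $G'$ as follows. For $u<v$, set $G'(u,v)=\tau$ if $u$ and $v$ are non-adjacent in $G$. Otherwise, choose $G'(u,v)$ uniformly and independently from $T$. Every independent set of $G$ is a $\Pi$-set of $G'$.

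For a nonempty $S\subseteq[n]$, let $\mathcal K_S$ be the maximal family of edge-disjoint $k$-cliques of $G[S]$ found by a fixed greedy procedure. Each of these cliques induces a copy of $H$ in $G'$ with probability at least $\theta$, independently of the others. So if $|\mathcal K_S|\ge3|S|\ln n/\theta$, then $S$ is a $\Pi$-set of $G'$ with probability at most $n^{-3|S|}$. By a union bound, with probability $1-o(1)$ every $\Pi$-set $S$ of $G'$ satisfies $|\mathcal K_S|=O(|S|\log n)$.

Write $g=g(n)$. If $G$ has no independent set of size $n/\sqrt g$, a single vertex achieves the required ratio. Otherwise, the assumed algorithm finds in $G'$ a $\Pi$-set $S$ with $|S|\ge\sqrt g$.

The edges of the cliques in $\mathcal K_S$ form a graph of average degree $O(\log n)$ on $S$. The minimum-degree greedy algorithm thus finds a set $S'\subseteq S$ of size $\Omega(|S|/\log n)=\Omega(g^{1/4})$ that spans none of these edges. By the maximality of $\mathcal K_S$, the graph $G[S']$ has no $k$-clique. The constructive form of the Erdős–Szekeres argument [5, 1] now finds in it an independent set of size at least $\lfloor|S'|^{1/(k-1)}\rfloor=\Omega(g^{1/(4k)})$. This proves the theorem with $\delta=1/(4k)$. ∎
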